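# The sharp Falconer threshold for planar triangles and for $d$-simplices in $\mathbb R^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A compact planar set of Hausdorff dimension greater than $3/2$ determines a positive-measure set of congruence classes of triangles. More generally, for $k\ge d\ge2$ the exact threshold for $(k+1)$-point configurations in $\mathbb R^d$ is $d-(d-1)/k$. For $k$-simplices with $k<d$ we obtain the sufficient threshold $\max\{k,(d+1)/2\}$.

## 1. Results

For $x_0,\dots,x_k\in\mathbb R^d$ put
$$\mathbf e(x_0,\dots,x_k)=\big(|x_i-x_j|\big)_{0\le i<j\le k,\ i<d},\qquad T_k(E)=\mathbf e(E^{k+1}).$$
For $k\le d$ these are all $\binom{k+1}2$ edge lengths. Up to a null set of degenerate simplices, $T_k(E)$ is then the set studied by Greenleaf, Iosevich, Liu and Palsson [GILP]. For $k\ge d$ there are $dk-\binom d2$ lengths, and they are generically local coordinates on the space of congruence classes.

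Let $\alpha_{k,d}$ be the infimum of those $\alpha$ for which $T_k(E)$ has positive Lebesgue measure whenever $E\subset\mathbb R^d$ is compact and $\dim_HE>\alpha$.

**Previous results.** The case $k=1$ is Falconer's distance problem, for which a solution was recently released [O]. That work is not used here. For $k\ge2$, the best results I know are the following.

* [GILP] proved $\alpha_{k,d}\le\frac{dk+1}{k+1}$ for $k\le d$, and $\alpha_{2,2}\le\frac85$. Their method was extended to $k>d$ in [CIMP]. Combined with the spherical averages of Du and Zhang [DZ], it gives
$$\alpha_{k,d}\le d-\frac{d-1}{k+1-1/d}.$$
This was the best bound for $k\ge d$. It equals $8/5$ for planar triangles and $27/11$ for tetrahedra in $\mathbb R^3$.
* For $k<d$, Iosevich, Pham, Pham and Shen [IPPS] obtained $\frac{d+k}2$, and Borges, Ou and Pasquariello [BOP] obtained $\frac{d^2+dk+k}{2d+1}$. Pham, Shen and Xue [PSX] obtained $d-1$, and obtained $k$ for Salem sets.
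* The lower bounds were $\alpha_{k,d}\ge\max\{k-1,d/2\}$ for $k\le d$, and the Erdoğan–Iosevich bound $\alpha_{2,2}\ge3/2$; see [GILP].

**Theorem 1.** *For all integers $k\ge d\ge2$,*
$$\alpha_{k,d}=d-\frac{d-1}{k}.$$
*Moreover, there is a compact set $E$ of exactly this dimension for which $T_k(E)$ is null. In particular, $\alpha_{2,2}=3/2$, $\alpha_{3,3}=7/3$, and $\alpha_{d,d}=d-1+1/d$.*

The upper bound comes from an estimate for the integral introduced in [GILP]. For $g\in O(d)$, let $\nu_g$ be the image of $\mu\times\mu$ under $(x,y)\mapsto x-gy$.

**Theorem 2.** *Let $k\ge d\ge2$, with $k$ real. Suppose $\mu$ is compactly supported in $\mathbb R^d$ and $\mu(B(x,r))\lesssim r^\alpha$, where $d-\frac{d-1}k<\alpha\le d$. Then $\nu_g$ has a density for almost every $g$, and*
$$\int_{O(d)}\int_{\mathbb R^d}\nu_g(z)^{k+1}\,dz\,dg<\infty .$$

A separate argument treats lower-dimensional simplices.

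**Theorem 3.** *For $2\le k<d$,*
$$\max\Big\{k-1+\frac1k,\ \frac d2\Big\}\le\alpha_{k,d}\le\max\Big\{k,\ \frac{d+1}2\Big\}.$$

This upper bound improves all those listed above when $2\le k\le d-2$. For $k=d-1$ it recovers [PSX]. I do not claim that it is sharp.

**Method.** An isometry $\gamma$ agrees on a hyperplane $H$ with its composition with the reflection in $H$. This lets us bound the integral in Theorem 2 by Radon transforms of the intersections of $\mu$ with its isometric copies (§6). An energy estimate on spheres shows that these intersections typically do not concentrate in thin boxes (§5). Under that condition, we estimate the Radon transform using the Ren–Wang Furstenberg theorem and induction on scales (§§3–4).

Planar incidence bounds under related box conditions are due to Demeter–Wang [DW] and Demeter–O'Regan [DO]. The multiscale argument is in the spirit of [OS], and Sobolev smoothing was used for Furstenberg problems in [DOV]. Recent hyperplane Furstenberg theorems related to §3 appear in [CS, N].

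## 2. Notation and quoted results

Measures are finite, positive and Borel. We write $\|\lambda\|$ for total mass and $\Pi\lambda$ for an image measure. A measure is *$\alpha$-Frostman* if $\lambda(B(x,r))\lesssim r^\alpha$ for all $x,r$. Implicit constants may depend on dimensions, exponents, $\varepsilon$ and Frostman constants, but not on scales.

In §§3–7,
$$n=d-1,\qquad k\ge d,\qquad p=k+1,\qquad t=\frac nk,\qquad \sigma=1-t,\qquad s=d-t .$$
Thus
$$\tfrac1k\le\sigma<1,\qquad k\sigma=k-n,\qquad s\ge\tfrac{d+1}2,\qquad n+1-2t=n-1+2\sigma=\sigma+s-1 .$$
For $x=(u,w)\in\mathbb R\times\mathbb R^n$ and $a\in\mathbb R^n$, put $\pi_ax=u+a\cdot w$. For dyadic $\Delta\le1$, put $\Lambda_\Delta=\Delta\mathbb Z^n\cap[0,1)^n$.

A nonempty finite set $X$, with at most one point in each dyadic $\Delta$-cube, is a *$(\Delta,\beta,C)$-set* if
$$\#(X\cap Q)\le C\,\ell(Q)^\beta\,\#X$$
for all dyadic cubes of side $\ell(Q)\in[\Delta,1]$.

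Let $I_\beta$ denote Riesz energy. Let $I_\beta^\Delta$ be the same energy with $|v|$ replaced by $|v|_\Delta=\max\{|v|,\Delta\}$. We use the following standard fact, in which $L=\log(2/\Delta)$.

**(E)** *If a probability measure carried by a subset $X$ of a fixed ball has $I^\Delta_\beta\le B$, then $X$ contains a $(\Delta,\beta,O(LB))$-set.*

To see this, delete the points where the potential exceeds $2B$. Pigeonhole to $\Delta$-cubes of comparable remaining mass and total mass $\gtrsim1/L$. Then choose a point of $X$ in each cube.

**Theorem A** (Ren–Wang [RW, Theorem 4.1]; for this dual form see [OPP, Theorem 3.6]). *Let $0<c\le1$, $0<\beta<2$ and $\varepsilon>0$. There is $\eta>0$ such that the following holds for small $\Delta$. Let $X$ be a $(\Delta,\beta,\Delta^{-\eta})$-set in a fixed bounded subset of $\mathbb R^2$. For each $(\xi,\zeta)\in X$, let $\Theta(\xi,\zeta)$ be a $(\Delta,c,\Delta^{-\eta})$-set in a fixed bounded interval. Then*
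$$\{(\theta,\xi+\theta\zeta):(\xi,\zeta)\in X,\ \theta\in\Theta(\xi,\zeta)\}$$
*meets at least $\Delta^{\varepsilon-\min\{c+\beta,\,(3c+\beta)/2,\,c+1\}}$ dyadic $\Delta$-squares.*

**Theorem B** (smoothing for the Radon transform). *For every real $\beta$, the operator $\mathcal RF(x)=\int F(a,\pi_ax)\,da$ maps $H^\beta_{\rm comp}(\mathbb R^{n+1})$ continuously to $H^{\beta+n/2}_{\rm loc}(\mathbb R^{n+1})$.*

This is classical: $\mathcal R$ is a Fourier integral operator of order $-n/2$ associated with a canonical graph [H, §25.3].

## 3. Incidences with well-distributed directions

**Proposition 3.1.** *Let $0<c\le n$ and $\varepsilon>0$, and put $q=\sigma+c+c/k$. There is $\eta>0$ such that the following holds for small $\Delta$. Let $f$ be a measure on $\mathbb R\times[0,1)^n$ satisfying*
$$f(Q)\le A\,\ell(Q)^{n+1-2t}$$
*for dyadic cubes with $\Delta\le\ell(Q)\le1$. For $f$-almost every $x$, let $Z(x)\subset\Lambda_\Delta$ be a $(\Delta,c,\Delta^{-\eta})$-set, depending measurably on $x$. If a family $P$ of dyadic $\Delta$-cubes covers all the points $(a,\pi_ax)$ with $a\in Z(x)$, then*
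$$\#P\ge\Delta^{\varepsilon-q}\,\|f\|/A .$$

*Proof.* Normalize $A=1$, and split $f$ according to the integer part of $u$. Since $|\pi_ax-u|\le n$, each cube of $P$ is needed for only $O(1)$ parts. We may therefore assume that $f$ is carried by $[0,1)^{n+1}$, that $0<\|f\|\le1$, and that $P$ lies in a fixed ball. Put $L=\log(2/\Delta)$.

**Case $c\le1$.** We restrict to a suitable two-dimensional plane. Choose $e\in S^{n-1}$ and $b\in B(0,1/(2\sqrt n))\subset\mathbb R^n$ independently and uniformly. Set
$$V=\{(\xi,\xi b+\zeta e):\xi,\zeta\in\mathbb R\},\qquad \vartheta(a)=\frac{a\cdot e}{1+a\cdot b}.$$
For $v\in\mathbb R^{n+1}$ and distinct $a,a'\in[0,1]^n$,
$$\Pr\big(\operatorname{dist}(v,V)\le2\Delta\big)\lesssim\Big(\frac{\Delta}{|v|_\Delta}\Big)^{n-1},\qquad
\Pr\big(|\vartheta(a)-\vartheta(a')|\le r\big)\lesssim\frac r{|a-a'|}.\tag{3.1}$$
For the first bound, write $v=(u,w)$. The event forces $\operatorname{dist}(w-ub,\mathbb Re)\lesssim\Delta$. Given $b$, this has probability $\lesssim(\Delta/|w-ub|)^{n-1}$. Considering $|u|\le|w|$ and $|u|>|w|$ separately gives $\mathbb E_b|w-ub|^{1-n}\lesssim|v|^{1-n}$. For the second bound, note that $a\mapsto a/(1+a\cdot b)$ is uniformly bi-Lipschitz on $[0,1]^n$, and average over $e$.

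By (3.1) and dyadic summation, for each $x$ the expectations of the left sides below satisfy the stated bounds:
$$\int_{\operatorname{dist}(x'-x,V)\le2\Delta}|x'-x|_\Delta^{-2\sigma}\,df(x')\lesssim L\Delta^{n-1},\tag{3.2}$$
$$\frac1{(\#Z(x))^2}\sum_{a,a'\in Z(x)}|\vartheta(a)-\vartheta(a')|_\Delta^{-c}\lesssim L^2\Delta^{-\eta}.\tag{3.3}$$
By Markov's inequality and Fubini, we can fix $b,e$ so that both bounds hold on a set of mass at least $\|f\|/2$.

The unit cube is covered by $O(\Delta^{1-n})$ sets $\{x:\operatorname{dist}(x-x_0,V)\le\Delta\}$, with $x_0$ in the cube. One of them contains a set $X'$ on which (3.2) and (3.3) hold and
$$f(X')\gtrsim\Delta^{n-1}\|f\|.$$
For $x\in X'$, let $(\xi,\zeta)$ be the coordinates of the orthogonal projection of $x-x_0$ to $V$. Let $\lambda$ be the normalized image of $f|_{X'}$ in these coordinates. By (3.2), $I^\Delta_{2\sigma}(\lambda)\le N$ for an integer $N\sim L/\|f\|$. By (3.3) and (E), each $\vartheta(Z(x))$, $x\in X'$, contains a $(\Delta,c,\Delta^{-2\eta})$-set.

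For $x\in X'$ and $a\in Z(x)$,
$$\big(\vartheta(a),\ \xi+\vartheta(a)\zeta\big)=\Big(\vartheta(a),\ \frac{\pi_ax-\pi_ax_0}{1+a\cdot b}\Big)+O(\Delta).$$
The main term is a Lipschitz function of $(a,\pi_ax)$. Hence the set $F$ of all points on the left meets $O(\#P)$ squares of side $\Delta$.

Now average $N$ translates of $\lambda$ by independent uniform vectors in $[0,1]^2$. Since $2\sigma<2$, the expected $I^\Delta_{2\sigma}$-energy of the average is at most $I^\Delta_{2\sigma}(\lambda)/N+O(1)=O(1)$. Fix translates with bounded energy. By (E), we obtain a $(\Delta,2\sigma,O(L))$-set of translated points $(\xi,\zeta)$. Each keeps the set of directions of a point of $X'$ from which it came.

A translation of $(\xi,\zeta)$ changes $F$ by a bounded shear and a translation. Thus Theorem A gives, for small $\eta$,
$$N\,\#P\gtrsim\Delta^{\varepsilon/2-c-\min\{2\sigma,\ \sigma+c/2,\ 1\}} .$$
The minimum is at least $\sigma+c/k$, because $c/k\le1/k\le\sigma$, $k\ge2$, and $c/k\le t$. This proves the first case.

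**Case $c>1$.** Here $n\ge2>2t$. Among covers of $\bigcup P$ by dyadic cubes with sides in $[\Delta,1]$, choose one minimizing $\sum\ell(Q)^q$. Let $P_\rho$ consist of its cubes of side $\rho$. By minimality,
$$\rho^q\,\#P_\rho\le\Delta^q\,\#P,\tag{3.4}$$
and a dyadic cube of side $r\in[\rho,1]$ contains at most $(r/\rho)^q$ members of $P_\rho$.

For some $\rho$, the proportion $\phi(x)$ of $a\in Z(x)$ with $(a,\pi_ax)\in\bigcup P_\rho$ satisfies $\int\phi\,df\gtrsim\|f\|/L$. These $a$ meet at least $\phi(x)\Delta^\eta\rho^{-c}$ dyadic $\rho$-cubes. Let $F$ be the indicator of the $C\rho$-neighbourhood of $\bigcup P_\rho$, with $C$ a large constant. Let $f_\rho$ be a nonnegative mollification of $f$ at scale $\rho$. Then
$$\int f_\rho\,\mathcal RF\gtrsim L^{-1}\Delta^\eta\rho^{n-c}\|f\|.$$

The Fourier formula for Riesz energy gives
$$\|f_\rho\|_{H^{-t}}^2\lesssim I_{n+1-2t}(f_\rho)\lesssim L\|f\|.$$
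Since $\int_{B(y,r)}F\lesssim\rho^{n+1}(r/\rho)^q$ for $r\ge\rho$, it also gives
$$\|F\|_{H^{t-n/2}}^2\lesssim I_{1+2t}(F)\lesssim L\,\#P_\rho\,\rho^{n+1}\max\{\rho^{n-2t},\rho^{n+1-q}\}.$$
Theorem B and duality now imply
$$\#P_\rho\gtrsim L^{-4}\Delta^{2\eta}\|f\|\,\rho^{-\min\{2c+1-2t,\ 2c+2-q\}} .$$
Both entries of the minimum are at least $q$. For the first, use $t\le1-1/k\le c(1-1/k)$. For the second, use $q\le c+1$. Now (3.4) finishes the proof, provided $\eta<\varepsilon/4$. ∎

## 4. A truncated Radon transform estimate

A *$(\delta,A)$-system* consists of a measure $f$ on $[0,1)^{n+1}$ and a Borel assignment $x\mapsto Y(x)\subset\Lambda_\delta$ such that
$$f\{x':|x'-x|\le\tau,\ |\pi_a(x'-x)|\le\rho\}\le A\rho^\sigma\tau^{s-1}\qquad(a\in Y(x),\ \ \rho,\tau\ge\delta).\tag{4.1}$$
No distribution condition is imposed on the sets $Y(x)$.

A *cell* is a dyadic $\delta$-cube $Q=(a+[0,\delta)^n)\times J$ with $a\in\Lambda_\delta$. Its *weight* is
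$$W(Q)=f\{x:a\in Y(x),\ \pi_ax\in J\}.$$
We have
$$W(Q)\lesssim A\delta^\sigma,\qquad \sum_QW(Q)=\int\#Y\,df\le\delta^{-n}\|f\|.\tag{4.2}$$

**Proposition 4.1.** *For every $\varepsilon>0$, every $(\delta,A)$-system satisfies*
$$\sum_QW(Q)^{k+1}\lesssim\delta^{-\varepsilon}(A\delta^\sigma)^k\|f\|.$$

*Proof.* Let $K(\delta)\ge1$ be the least constant such that
$$\sum_{W(Q)\ge h}W(Q)\le K(\delta)\,(A\delta^\sigma/h)^k\,\|f\|\tag{4.3}$$
for all systems at scale $\delta$ and all $h>0$. It is finite by (4.2).

It suffices to prove $K(\delta)\lesssim\delta^{-\varepsilon}$ for every $\varepsilon$. Indeed, cells of weight at most $A\delta$ contribute at most $(A\delta)^k\delta^{-n}\|f\|=(A\delta^\sigma)^k\|f\|$. The other weights lie in $O(\log(2/\delta))$ dyadic ranges, to which (4.3) applies.

Fix $0<\varepsilon<1$. Choose $\eta\in(0,1/2)$ which works in Proposition 3.1 for all $c$ in the finite set $\mathcal C=\varepsilon\mathbb Z\cap(0,n]$. Put $\theta=\eta/n$ and $\eta_0=\theta^{\lceil n/\eta\rceil}$. Assume that $\delta$ is small, and put $L=\log(2/\delta)$.

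**Step 1: finding a well-distributed piece.** Suppose $Y\subset\Lambda_\delta$ and $\#Y\ge\delta^{-\varepsilon}$. We claim that there are $c\in\mathcal C$ and a dyadic cube $B=b+[0,r)^n$ such that, with $\Delta=\delta/r$ and $Z=((Y\cap B)-b)/r$,
$$\Delta\le\delta^{\eta_0},\qquad Z\text{ is a }(\Delta,c,\Delta^{-\eta})\text{-set},\qquad\#Z\le\Delta^{-c-\varepsilon}.\tag{4.4}$$

Let $\kappa_j$ be the maximum of
$$\frac{\log\#(Y\cap B)}{\log(\ell(B)/\delta)}$$
over dyadic cubes $B\subset[0,1)^n$ that meet $Y$ and satisfy $\ell(B)/\delta\ge\delta^{-\theta^j}$. Then $\varepsilon\le\kappa_0\le\kappa_1\le\dots\le n$. Hence $\kappa_{j+1}\le\kappa_j+\eta$ for some $j\le\lceil n/\eta\rceil$.

Take $B$ attaining $\kappa_j$. Then $\Delta\le\delta^{\theta^j}$ and $\#Z=\Delta^{-\kappa_j}$. Every dyadic $B'\subset B$ of side $r'\ge\delta$ satisfies
$$\#(Y\cap B')\le\Delta^{-\eta}(r'/\delta)^{\kappa_j}=\Delta^{-\eta}(r'/r)^{\kappa_j}\#Z .$$
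If $r'/\delta\ge\delta^{-\theta^{j+1}}$, this follows from the bound on $\kappa_{j+1}$. Otherwise it follows from $\#(Y\cap B')\le\delta^{-n\theta^{j+1}}\le\Delta^{-\eta}$. Rounding $\kappa_j$ down to an element of $\mathcal C$ proves (4.4).

**Step 2: choosing a common scale.** Consider a system, normalized so that $A=1$. Let $P$ be its set of cells of weight at least $h$, and assume $P\ne\emptyset$. Delete from $Y(x)$ all $a$ for which $(a,\pi_ax)\notin\bigcup P$. The weights of the cells in $P$ are unchanged. We must bound
$$I:=\sum_{Q\in P}W(Q)=\int\#Y\,df\ \ge\ h\,\#P.$$
If $I\le2\delta^{-\varepsilon}\|f\|$, then (4.3) holds with constant $O(\delta^{-\varepsilon})$, because $h\lesssim\delta^\sigma$.

Otherwise, repeatedly remove from each $Y(x)$ a piece as in Step 1, until fewer than $\delta^{-\varepsilon}$ points remain. Each cube is used at most once for a given $x$. There are finitely many possible sets $Y(x)$, so the choices can be made measurably.

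The pieces account for at least half of $I$, and there are $O(L)$ possible pairs $(r,c)$. Fix the pair with the largest contribution. Let $Y_1(x)\subset\Lambda_r$ be the set of corners $b$ of the pieces of this type. Let $Z_b(x)$ be the corresponding rescaled pieces. Then
$$I_1:=\int\#Y_1\,df\gtrsim L^{-1}\Delta^{c+\varepsilon}I.\tag{4.5}$$

**Step 3: using the estimate at scale $r$.** Let $S\subset[0,1)^{n+1}$ be a dyadic cube of side $\tau\in[\Delta,1]$. Map $S$ homothetically onto $[0,1)^{n+1}$, and transport $f|_S$ and $Y_1$ without changing masses.

The result is an $(r,C\tau^{n+1-2t})$-system. Indeed, each $b\in Y_1(x)$ is within $O(r)$ of some $a\in Y(x)$, so
$$|\pi_a(x'-x)-\pi_b(x'-x)|\lesssim r\tau\qquad(x,x'\in S).$$
For $\rho',\tau'\ge r$, apply (4.1) with the parameters $C\rho'\tau$ and $\tau'\tau$. Both are at least $r\Delta=\delta$.

Define $h_1$ by
$$h_1^k=C_1L\,K(r)\,r^{k\sigma}\|f\|/I_1.\tag{4.6}$$
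In each of these rescaled systems, mark the pairs $(x,b)$ whose cell has weight at least $h_1\tau^{n+1-2t}$. Measure pairs by $f$ times counting measure. By (4.3), the pairs marked for $S$ have measure $\lesssim K(r)(r^\sigma/h_1)^kf(S)$. Summing over $S$ and $\tau$, all marked pairs have measure at most $I_1/2$, provided $C_1$ is large.

Let $X_b$ be the set of $x$ for which $b\in Y_1(x)$ and $(x,b)$ is unmarked. Then $\sum_bf(X_b)\ge I_1/2$. For every $S$ as above and every interval $J$ of length $r\tau$,
$$f\{x\in X_b\cap S:\pi_bx\in J\}\lesssim h_1\tau^{n+1-2t}.\tag{4.7}$$

**Step 4: passing from $r$ to $\delta$.** Put $\Phi_b(u,w)=(\pi_b(u,w)/r,\ w)$. The preimage under $\Phi_b$ of a $\tau$-cube has diameter $O(\tau)$, and its $\pi_b$-image has length $r\tau$. By (4.7), the measure $\Phi_b(f|_{X_b})$ satisfies the hypothesis of Proposition 3.1 with $A\lesssim h_1$.

Moreover,
$$\pi_{a'}\Phi_bx=r^{-1}\pi_{b+ra'}x .$$
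So the cells of $P$ above $b+[0,r)^n$, after rescaling, cover the points required by Proposition 3.1 for the sets $Z_b(x)$. Apply that proposition and sum over $b$:
$$I/h\ge\#P\gtrsim\Delta^{\varepsilon-\sigma-c-c/k}\,I_1/h_1.$$
Raise this to the power $k$, and insert (4.6) and (4.5). The powers involving $c$ cancel, leaving
$$I\lesssim L^{k+2}\Delta^{-(2k+1)\varepsilon}K(r)\,(\delta^\sigma/h)^k\|f\|.$$
Since $\Delta\le\delta^{\eta_0}$, the factor $O(L^{k+2})$ is at most $\Delta^{-\varepsilon}$ for small $\delta$. Thus, for all small $\delta$,
$$K(\delta)\le\max\Big\{C\delta^{-\varepsilon},\ \max_{\delta<r\le1}(r/\delta)^{(2k+2)\varepsilon}K(r)\Big\}.$$
Induction over dyadic scales gives $K(\delta)\lesssim\delta^{-(2k+2)\varepsilon}$. As $\varepsilon$ is arbitrary, the proof is complete. ∎

For a function $F\ge0$ on $\mathbb R^d$, define
$$U_F(y,\omega)=\int F(y+v)\,|v\cdot\omega|^{-\sigma}|v|^{1-s}\,dv .$$
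Below, $d\omega$ is the uniform probability measure on $S^{d-1}$, and $dS$ is surface measure.

**Corollary 4.2.** *Let $0<\delta<1$. Let $f,F\ge0$ be bounded Borel functions supported in $B(0,1/3)\subset\mathbb R^d$, with $f(y)\le F(y')$ whenever $|y-y'|\le\delta$. Then, for all $A,\varepsilon>0$,*
$$\int_{S^{d-1}}\int_{\mathbb R}\Big(\int_{y\cdot\omega=h}f(y)\,\mathbf 1\{U_F(y,\omega)\le A\}\,dS(y)\Big)^p\,dh\,d\omega\lesssim\delta^{-\varepsilon}A^k\|F\|_1 .$$

*Proof.* Using signed permutations of coordinates, we may restrict to $\omega=(1,a)/|(1,a)|$ with $a\in[0,1)^n$. Translate the supports into $[0,1)^d$. Parametrize the hyperplanes as $\{\pi_ay=z\}$, and their points as $y=(z-a\cdot w,w)$. All Jacobians are comparable to $1$.

Choose a dyadic $\delta_1\in(\delta/(2d),\delta/d]$. Let $Y(x)$ consist of those points of $\Lambda_{\delta_1}$ for which (4.1) holds at scale $\delta_1$, for the measure $F\,dx$ and the constant $CA$. This defines a $(\delta_1,CA)$-system.

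Let $(a,z)$ lie in the cell $Q=(a_0+[0,\delta_1)^n)\times J$. Suppose that $y=(z-a\cdot w,w)$ has $f(y)>0$ and $U_F(y,\omega)\le A$. Every $x=(u,w)$ with $\pi_{a_0}x\in J$ satisfies $|x-y|\le d\delta_1\le\delta$. Hence $F(x)\ge f(y)$.

Also, within $[0,1)^d$, the box in (4.1) for $(x,a_0)$ is contained in
$$\{y+v:|v|\lesssim\tau,\ |v\cdot\omega|\lesssim\rho\}.$$
Its $F$-mass is therefore $\lesssim A\rho^\sigma\tau^{s-1}$. So $a_0\in Y(x)$, if $C$ is large.

For each $w$ these $u$ fill an interval of length $\delta_1$. The inner integral in the statement is thus $\lesssim W(Q)/\delta_1$. The whole expression is $\lesssim\delta_1^{n-k}\sum_QW(Q)^{k+1}$. Apply Proposition 4.1 and $k\sigma=k-n$. ∎

## 5. Energies on spheres

The first lemma is a localized form of classical estimates of Falconer and Peres–Schlag [PS].

**Lemma 5.1.** *Let $\lambda_1,\lambda_2$ be $\alpha_1$- and $\alpha_2$-Frostman measures on $\mathbb R^D$, with $\alpha_1+\alpha_2>D+1$. Suppose they are supported in balls of radii $\rho$ and $\tau$, respectively. Let $\Pi_y(x)=x\cdot y+\phi(x)$, where $\phi$ is any real Borel function. Then, uniformly in $\phi$,*
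$$\int\|\Pi_y\lambda_1\|_{L^2(\mathbb R)}^2\,d\lambda_2(y)\lesssim\rho^{\alpha_1-1}\tau^{\alpha_2-1}\|\lambda_1\|.$$

*Proof.* Translate and dilate both balls to the unit ball, and divide the measures by $\rho^{\alpha_1}$ and $\tau^{\alpha_2}$. This changes $\phi$, translates the values of $\Pi_y$, and rescales them by $\rho\tau$. So it suffices to treat the unit ball.

Let $G$ be the Fourier transform of $\psi\lambda_1$, where $|\psi|\le1$. Mollification at scale $1/R$ and Plancherel give
$$\int_{|\xi|\le R}|G|^2\lesssim R^{D-\alpha_1}\|\lambda_1\|\qquad(R\ge1).\tag{5.1}$$
Take $\chi\in C_c^\infty$ equal to $1$ on the unit ball. Then $|G|^2\lesssim|G|^2*|\widehat\chi|$, and for $R\geq 1$,
$$\int|\widehat\chi(Ry-\xi)|\,d\lambda_2(y)\lesssim R^{-\alpha_2}(1+|\xi|/R)^{-2D}.$$
Together with symmetry and the trivial bound for $|R|\le1$, these estimates give
$$\int|G(Ry)|^2\,d\lambda_2(y)\lesssim(1+|R|)^{D-\alpha_1-\alpha_2}\|\lambda_1\|\qquad(R\in\mathbb R).\tag{5.2}$$
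So far no condition on $\alpha_1+\alpha_2$ has been used. For each $R$, take $\psi=e^{-2\pi iR\phi}$, so that $G(Ry)=\widehat{\Pi_y\lambda_1}(R)$. Integrating in $R$ proves the lemma. ∎

Let $\iota_\omega v=v-2(v\cdot\omega)\omega$. For nonnegative Borel functions on $\mathbb R^d$, define
$$\mathcal B(\phi,\psi)=\iint\phi(v)\,\psi(\iota_\omega v)\,|v\cdot\omega|^{-\sigma}|v|^{1-s}\,dv\,d\omega .$$

Fix $v$ with $|v|=r$, and let $\theta\in[0,\pi/2]$ be the angle between $v$ and the line $\mathbb R\omega$. Then $v'=\iota_\omega v$ makes angle $2\theta$ with $-v$, and
$$|v-v'|=2|v\cdot\omega|=2r\cos\theta.$$
Comparing $\sin^{d-2}\theta\,d\theta$ with $\sin^{d-2}(2\theta)\,d\theta$ shows that $v'$ has distribution $c_d\,r^{-1}|v-v'|^{2-d}\,dS(v')$ on the sphere of radius $r$. Since $d-2+\sigma=s-1$,
$$\mathcal B(\phi,\psi)=c\int_0^\infty r^{-s}\iint_{|v|=|v'|=r}\frac{\phi(v)\psi(v')}{|v-v'|^{s-1}}\,dS(v)\,dS(v')\,dr.\tag{5.3}$$
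The Riesz kernel is positive definite. Hence Cauchy–Schwarz and rotation invariance give
$$\mathcal B(\phi,\psi\circ g)^2\le\mathcal B(\phi,\phi)\,\mathcal B(\psi,\psi)\qquad(g\in O(d)).\tag{5.4}$$
For a function $m\ge0$, put $\mathcal E_m(y)=\mathcal B\big(m(y+\cdot),m(y+\cdot)\big)$.

**Lemma 5.2.** *Let $\alpha>s$. If $\lambda$ and $m\,dx$ are $\alpha$-Frostman and supported in the unit ball, then $\int\mathcal E_m\,d\lambda\lesssim\|m\|_1$.*

*Proof.* Decompose (5.3) into the ranges $r\in(\tau/2,\tau]$ and $|v-v'|\in(\rho/2,\rho]$, with dyadic $\rho\le2\tau\le4$. In such a range, $y+v$ and $y+v'$ both lie in $3Q$ for some dyadic $\rho$-cube $Q$. Put
$$D_Q(y,r)=\int_{|x-y|=r}m\mathbf 1_{3Q}\,dS.$$
Then
$$\mathcal E_m(y)\lesssim\sum_{\rho,\tau}\tau^{-s}\rho^{1-s}\sum_Q\int_{\tau/2}^\tau D_Q(y,r)^2\,dr .$$

The last integral vanishes unless $y$ is within $O(\tau)$ of $Q$. For
$$\Pi_y(x)=x\cdot y-\tfrac12|x|^2=\tfrac12\big(|y|^2-|x-y|^2\big),$$
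we have $\|\Pi_y(m\mathbf 1_{3Q}\,dx)\|_2^2=\int D_Q(y,r)^2\,dr/r$. Since $2\alpha>d+1$, Lemma 5.1 gives
$$\int\!\!\int_{\tau/2}^\tau D_Q(y,r)^2\,dr\,d\lambda(y)\lesssim\tau(\rho\tau)^{\alpha-1}\int_{3Q}m .$$
Therefore $\int\mathcal E_m\,d\lambda\lesssim\|m\|_1\sum_{\rho,\tau}(\rho\tau)^{\alpha-s}\lesssim\|m\|_1$. ∎

## 6. Proof of Theorem 2

We may assume that $\mu$ is a probability measure supported in $B(0,1/4)$. Write isometries as $\gamma y=gy+z$. The measure $d\gamma=dg\,dz$ is invariant under right multiplication.

Let $\varphi_\delta$ be the convolution of the normalized indicator of $B(0,\delta)$ with itself. Put $\nu^\delta(\gamma)=(\nu_g*\varphi_\delta)(z)$. We first prove
$$\|\nu^\delta\|_{L^p(d\gamma)}\lesssim\delta^{-\varepsilon}\qquad(\varepsilon>0,\ \ 0<\delta<1/100).\tag{6.1}$$

**Step 1: decomposing $\mu$.** For a measure $\lambda\le\mu$ and $l=1,2,3$, put
$$\lambda^{(l)}(y)=\delta^{-d}\lambda\big(\overline B(y,l\delta)\big).$$
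The measures $\lambda^{(l)}dy$ are uniformly $\alpha$-Frostman and have mass comparable to $\|\lambda\|$. Also,
$$\lambda^{(l)}(y)\le\lambda^{(l+1)}(y')\qquad(|y-y'|\le\delta,\ \ l=1,2).\tag{6.2}$$

By Lemma 5.2, there is a constant $A$, independent of $\lambda$ and $\delta$, such that $\{\mathcal E_{\lambda^{(3)}}\le A\}$ carries at least half the mass of $\lambda$. Let $\lambda_0$ be the restriction of $\lambda$ to this set. If $\lambda_0^{(1)}(y)>0$, the set contains a point $y'$ within $\delta$ of $y$. By (6.2),
$$\mathcal E_{\lambda_0^{(2)}}(y)\le\mathcal E_{\lambda^{(3)}}(y')\le A .$$
Start with $\lambda=\mu$ and repeat on the remainder. This gives $\mu=\sum_{j\ge0}\mu_j$, where
$$\|\mu_j\|\le2^{-j},\qquad \mathcal E_{\mu_j^{(2)}}\le A\ \text{ on }\ \{\mu_j^{(1)}>0\}.\tag{6.3}$$

**Step 2: reflecting.** Fix $i,j$, and set
$$f_\gamma(y)=\mu_i^{(1)}(\gamma y)\mu_j^{(1)}(y),\qquad F_\gamma(y)=\mu_i^{(2)}(\gamma y)\mu_j^{(2)}(y),\qquad N_{ij}(\gamma)=\int f_\gamma .$$
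Then $\nu^\delta=c_d\sum_{i,j}N_{ij}$. By (6.2), each pair $(f_\gamma,F_\gamma)$ satisfies the hypotheses of Corollary 4.2. Abbreviate $U_\gamma=U_{F_\gamma}$, and define
$$R(\gamma,\omega,h)=\int_{y\cdot\omega=h}f_\gamma(y)\,\mathbf 1\{U_\gamma(y,\omega)\le2A\}\,dS(y).$$

Let $\iota_{\omega,h}$ be the reflection in the hyperplane $\{y\cdot\omega=h\}$. For $y$ on this hyperplane,
$$f_{\gamma\iota_{\omega,h}}(y)=f_\gamma(y),\qquad \gamma\iota_{\omega,h}(y+v)=\gamma y+g\iota_\omega v.\tag{6.4}$$
Suppose $f_\gamma(y)>0$. The second identity in (6.4), together with (5.4) and (6.3), gives
$$\int U_{\gamma\iota_{\omega,y\cdot\omega}}(y,\omega)\,d\omega=\mathcal B\big(\mu_j^{(2)}(y+\cdot),\ \mu_i^{(2)}(\gamma y+g\,\cdot)\big)\le A .$$
Thus the integrand is at most $2A$ on a set of $\omega$ of measure at least $1/2$. Fubini and the first identity in (6.4) now give
$$N_{ij}(\gamma)\le2\int_{S^{d-1}}\int_{-1}^1R(\gamma\iota_{\omega,h},\omega,h)\,dh\,d\omega .$$

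Apply Hölder's inequality and integrate in $\gamma$. For each $(\omega,h)$, right invariance removes the reflection. Corollary 4.2 then yields
$$\int N_{ij}^p\,d\gamma\lesssim\iiint R(\gamma,\omega,h)^p\,dh\,d\omega\,d\gamma\lesssim\delta^{-\varepsilon}\int\|F_\gamma\|_1\,d\gamma\lesssim\delta^{-\varepsilon}2^{-i-j}.$$
Summing the $L^p$ norms over $i,j$ proves (6.1).

**Step 3: removing the loss.** We have $|\widehat{\nu_g}(\xi)|=|\widehat\mu(\xi)||\widehat\mu(g^{-1}\xi)|$. Apply (5.1), and apply (5.2) with $\lambda_2$ the surface measure on $S^{d-1}$. For $R\ge1$ this gives
$$\int\!\!\int_{|\xi|\sim R}|\widehat{\nu_g}(\xi)|^2\,d\xi\,dg\lesssim R^{d+1-2\alpha}.$$
Since $2\alpha>d+1$, the measures $\nu_g$ have a density $\nu\in L^2(d\gamma)$, and $\|\nu^\delta-\nu\|_2\lesssim\delta^\beta$ for some $\beta>0$.

Choose $k'>k$ with $\alpha>d-(d-1)/k'$. Estimate (6.1), applied with $k'$, gives
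$$\|\nu^\delta-\nu^{\delta/2}\|_{k'+1}\lesssim\delta^{-\varepsilon}\qquad\text{for every }\varepsilon>0.$$
Interpolating with the $L^2$ bound, we obtain $\|\nu^\delta-\nu^{\delta/2}\|_{k+1}\lesssim\delta^{\beta'}$ for some $\beta'>0$. Summing over dyadic $\delta$ shows that $\nu\in L^{k+1}$. ∎

## 7. Proof of Theorem 1

**Sufficiency.** This step is the criterion of [GILP]; we include a proof. Suppose $\dim_HE>s$. Choose an $\alpha$-Frostman probability measure $\mu$ on $E$ with $\alpha>s$. Let $\Gamma$ be the distribution of
$$\big(g(x_1-x_0),\dots,g(x_k-x_0)\big)\in\mathbb R^{dk}$$
under $dg\times\mu^{k+1}$.

Let $m$ be the convolution of $\mu$ with the normalized indicator of $B(0,\delta)$. Define $\Gamma_\delta$ in the same way as $\Gamma$, using $m\,dx$. The function
$$\varrho(x_0,\dots,x_k)=\int\prod_{i=0}^km(\gamma x_i)\,d\gamma$$
is invariant under isometries, and $\varrho(0,v_1,\dots,v_k)$ is the density of $\Gamma_\delta$. Therefore
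$$\|\Gamma_\delta\|_2^2=\int\varrho(\mathbf x)\prod_{i=0}^km(x_i)\,d\mathbf x=\int(\nu^\delta)^{k+1}\,d\gamma\le\|\nu\|_{k+1}^{k+1}.$$
By Theorem 2, the weak limit $\Gamma$ has an $L^2$ density.

The map $v\mapsto\mathbf e(0,v)$ is a submersion on an open set of full measure. Indeed, group the edges by their later vertex $x_j$. The derivative is then block triangular. Its $j$th diagonal block has rows parallel to $x_j-x_i$, $i<\min\{j,d\}$, and these are generically independent.

Hence the image of $\Gamma$ is an absolutely continuous probability measure. It is carried by $T_k(E)$, so $T_k(E)$ has positive measure.

**Sharpness.** Take a sufficiently rapidly increasing sequence of integers $N_j$. Put $\delta_j=(jN_j)^{-1/\sigma}$, and define
$$C=\{x\in[0,1]:\operatorname{dist}(x,N_j^{-1}\mathbb Z)\le\delta_j\text{ for all }j\},\qquad E=C\times[0,1]^{d-1}.$$
An interval of length $\sim\delta_{j-1}$ contains $\gtrsim N_j\delta_{j-1}$ full intervals of generation $j$, separated by gaps $\gtrsim1/N_j$. The standard Cantor set estimate [F, Example 4.6] gives $\dim_HC\ge\sigma$. The natural covers give the reverse inequality. Hence $\dim_HE=d-1+\sigma=s$.

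Let $\Omega\subset\mathbb R^{dk}$ be the compact set of all $(g(x_i-x_0))_{i=1}^k$ with $x_i\in E$ and $g\in O(d)$. For $v\in\Omega$, the unit vector $\omega=ge_1$ satisfies
$$\operatorname{dist}(v_i\cdot\omega,N_j^{-1}\mathbb Z)\le2\delta_j\qquad(1\le i\le k).$$
Approximating $\omega$ by a point of a $\delta_j$-net of the sphere, we find
$$|\Omega|\lesssim\delta_j^{-(d-1)}(N_j\delta_j)^k=(N_j\delta_j^\sigma)^k=j^{-k}.$$
Thus $|\Omega|=0$.

Let $\Sigma$ be the subspace defined by $v_i\in\operatorname{span}(e_1,\dots,e_i)$ for $i<d$. It has dimension $dk-\binom d2$ and meets every $O(d)$-orbit. Since $\Omega$ is $O(d)$-invariant, successive polar coordinates give
$$|\Omega|=c\int_{\Omega\cap\Sigma}\ \prod_{i<d}|v_i\cdot e_i|^{d-i}\,dv .$$
So $\Omega\cap\Sigma$ is null in $\Sigma$. The set $T_k(E)$ is its Lipschitz image in a space of the same dimension, and is therefore null. ∎

## 8. Proof of Theorem 3

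The lower bound $d/2$ is in [GILP]. The bound $k-1+1/k$ follows by placing the example of Theorem 1 in a $k$-plane. We prove the upper bound.

Write $\dim\lambda\ge\beta$ if $\lambda$ vanishes on Borel sets of Hausdorff dimension less than $\beta$. Equivalently, for each $\beta'<\beta$, $\lambda$ is a countable sum of compactly supported $\beta'$-Frostman measures. Call a measure *nondegenerate* if it vanishes on hyperplanes.

**Theorem C** (Ren [R, Theorem 1.13]). *Let $j\in\{1,\dots,D-1\}$ and $j-1<\beta'<\beta\le j$. Let $\lambda_1,\lambda_2$ be $\beta$-Frostman measures with separated compact supports in $\mathbb R^D$, both vanishing on affine $j$-planes. For every $\varepsilon>0$ there is a set $G$ with $(\lambda_1\times\lambda_2)(G^c)<\varepsilon$ such that*
$$\lambda_2\{y\in T:(x,y)\in G\}\le Cr^{\beta'}$$
*for every $x\in\operatorname{supp}\lambda_1$ and every $r$-tube $T$ through $x$. Here $C$ is independent of $x,r,T$.*

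Ren's statement also discards pairs lying in heavy $r_0$-neighbourhoods of $j$-planes. Under our hypothesis, compactness shows that there are none when $r_0$ is small.

Decompose a measure into Frostman pieces, use a Whitney decomposition off the diagonal, and let $\varepsilon\to0$. This gives the following consequence.

**(R)** *Let $\lambda$ be nondegenerate on $\mathbb R^D$, $D\ge2$, with $\dim\lambda\ge\beta$. For $\lambda$-almost every $x$, its radial projection from $x$ to $\mathbb P^{D-1}$ is nondegenerate and has dimension at least $\min\{\beta,D-1\}$.*

By using an affine chart, (R) also applies to measures on $\mathbb P^D$.

**Slicing.** Say that a real function $\Pi$ *slices $\lambda$ with dimension $\beta$* if $\lambda=\int_{\mathbb R}\lambda_h\,dh$, where $\lambda_h$ is carried by $\Pi^{-1}(h)$ and $\dim\lambda_h\ge\beta$ for almost every $h$. In particular, $\Pi\lambda$ is then absolutely continuous. A sufficient condition is
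$$\sum_{Q\text{ dyadic},\ \ell(Q)\le1}\ell(Q)^{-\beta'}\|\Pi(\lambda|_Q)\|_2^2<\infty\qquad\text{for all }\beta'<\beta.\tag{8.1}$$
Indeed, (8.1) makes $\Pi\lambda$ absolutely continuous, so we can disintegrate with respect to $dh$. The density of $\Pi(\lambda|_Q)$ is $h\mapsto\lambda_h(Q)$. Thus (8.1) says that almost every slice has finite dyadic $\beta'$-energy.

Applying Lemma 5.1 to each $\lambda|_Q$ gives two statements.

**(S1)** *If $\mu$ is compactly supported and $\alpha$-Frostman on $\mathbb R^d$, with $2\alpha>d+1$, then $x\mapsto|x-y|^2$ slices $\mu$ with dimension $\alpha-1$ for $\mu$-almost every $y$.*

**(S2)** *Suppose $\dim\lambda\ge\beta>1$ on $\mathbb R^D$, and $\dim\kappa\ge\beta_1>D-\beta$ on $\mathbb P^{D-1}$. Then $x\mapsto x\cdot\omega$ slices $\lambda$ with dimension $\beta-1$ for $\kappa$-almost every $[\omega]$.*

For (S1), take $\phi(x)=-|x|^2/2$. For (S2), first decompose both measures into Frostman pieces with slightly smaller exponents. Then take $\phi=0$, lift $\kappa$ to the sphere, and let $\lambda_2$ be the distribution of $r\omega$ with $r$ uniform in $[1,2]$. This raises the Frostman exponent of $\kappa$ by one.

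**Lemma 8.1.** *Let $j$ be an integer with $1\le j<\beta\le D$, and let $\alpha+\beta>D$. Suppose $\dim\lambda\ge\beta$ on $\mathbb R^D$. Let $\kappa$ be a nondegenerate measure on $\mathbb P^{D-1}$ with $\dim\kappa\ge\min\{\alpha,D-1\}$. Then, for $\kappa^j$-almost every $([\omega_1],\dots,[\omega_j])$, the image of $\lambda$ under $x\mapsto(x\cdot\omega_i)_{i=1}^j$ is absolutely continuous.*

*Proof.* We have $\min\{\alpha,D-1\}>D-\beta$. By (S2), almost every $\omega_1$ slices $\lambda$ with dimension $\beta-1$. This proves the case $j=1$.

If $j\ge2$, then $D\ge3$. Translate the slices into $\omega_1^\perp$. The image of $\kappa$ in $\mathbb P(\omega_1^\perp)$ under orthogonal projection is its radial projection from $[\omega_1]$. By (R), for almost every $\omega_1$ it is nondegenerate and has dimension at least $\min\{\alpha,D-2\}$.

Apply the induction hypothesis to almost every slice, with parameters $(D-1,\beta-1,j-1)$. On a slice, replacing $\omega_i$ by its projection to $\omega_1^\perp$ changes $x\cdot\omega_i$ only by a constant. Fubini completes the induction. ∎

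Now let $\mu$ be an $\alpha$-Frostman probability measure on $E$, with $\alpha>\max\{k,(d+1)/2\}$. Restrict $\mu$ to an affine subspace of least dimension that has positive mass, and renormalize. That dimension is greater than $k$, and the condition on $\alpha$ persists. So we may assume that $\mu$ is nondegenerate.

For almost every $x_0$, (S1) slices $\mu$ by spheres centred at $x_0$, with dimension $\alpha-1$. By (R), the radial projection $\kappa$ of $\mu$ from $x_0$ is nondegenerate and has dimension at least $\min\{\alpha,d-1\}$. Since $\alpha-1>k-1$ and $2\alpha-1>d$, Lemma 8.1 applies to these slices with $D=d$, $\beta=\alpha-1$ and $j=k-1$.

We have the identity
$$|x-x_i|^2=|x-x_0|^2-2(x-x_0)\cdot(x_i-x_0)+|x_i-x_0|^2 .$$
By Fubini, the image of $\mu$ under $x\mapsto(|x-x_i|)_{0\le i<k}$ is therefore absolutely continuous for $\mu^k$-almost every $(x_0,\dots,x_{k-1})$. Taking marginals gives the same conclusion with fewer centres.

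Finally, add the vertices one at a time, as in [IPPS, PSX]. Given almost any $x_0,\dots,x_{j-1}$, the vector of distances from $x_j$ to these points has an absolutely continuous distribution. By induction and Fubini, the joint distribution of all $\binom{k+1}2$ distances is absolutely continuous. Hence $T_k(E)$ has positive measure. ∎
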